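\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, fullpage, enumitem, hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Subconvexity for $\GL(n+1)\times\GL(n)$ $L$-Functions of Newforms of the Same Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

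\begin{abstract}
Let $n\geq2$, and let $\pi$ and $\sigma$ be generated by Hecke--Maass newforms on $\GL(n+1)$ and $\GL(n)$ with bounded spectral parameters and the same level $q\to\infty$. Suppose that the product of their nebentypus characters is primitive modulo $q$, so that $\pi\times\sigma$ has conductor $q^{2n}$. We prove the subconvex bound
\[
L(1/2,\pi\times\sigma)\ll q^{n/2-\delta_n+\eps},\qquad \delta_n=\frac1{144(n+1)^2(2n+5)}.
\]
The same bound holds when the archimedean components are arbitrary but fixed. The level can be any integer, in particular a prime, and neither self-duality nor the Ramanujan conjecture is assumed. The conductor drops considerably in this family: for ramified principal series, only $2n$ of the $n(n+1)$ local parameters of $\pi\times\sigma$ are ramified.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The size of an automorphic $L$-function on the critical line is measured against its analytic conductor $C$. The functional equation and interpolation give the convexity bound $C^{1/4+\eps}$, while the Lindel\"of hypothesis predicts $C^\eps$. The subconvexity problem for a family asks for the bound $C^{1/4-\delta}$ with a fixed $\delta>0$. We solve it in every rank for Rankin--Selberg convolutions on $\GL(n+1)\times\GL(n)$ of two newforms of a common level whose characters have primitive product.

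\subsection{History of the problem}
In the level aspect the first result is Burgess's bound for Dirichlet $L$-functions \cite{Bur63}. Degree two was treated by Duke, Friedlander and Iwaniec \cite{DFI93, DFI02} by amplification. For $\GL(2)\times\GL(2)$ with one form fixed there are the works of Kowalski, Michel and VanderKam \cite{KMV02} and of Michel and Venkatesh \cite{MV10}; see \cite{HY26, Yan26} for recent explicit exponents. Hu, Michel and Nelson \cite{HMN22} allow both $\GL(2)$ forms to vary and to ramify at the same places.

For $\GL(3)\times\GL(2)$ with a fixed $\GL(3)$ form, subconvex bounds in various aspects are due to Xiaoqing Li \cite{Li11}, Munshi \cite{Mun22} and Sharma \cite{Sha22}, among others. Kumar, Munshi and Singh \cite{KMS24} let both levels vary over distinct primes in a suitable range.

In arbitrary rank, Nelson treated the spectral aspect for $\mathrm U(n+1)\times\mathrm U(n)$ \cite{Nel23} and for standard $L$-functions \cite{Nel21}. For $\mathrm U(n+1)\times\mathrm U(n)$, Marshall \cite{Mar23} treated the depth aspect, and Hu and Nelson \cite{HN23} allowed the ramified prime to vary. These works are the closest to ours in method. They assume that the conductor does not drop, so that all local parameters of the $L$-function are comparably large. For general Rankin--Selberg $L$-functions, the weak subconvexity theorem of Soundararajan and Thorner \cite{ST19} gives no power saving.

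\subsection{Motivation and statements of the results}
Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $\GL_{n+1}(\A)$ and $\GL_n(\A)$, where $\A$ is the ring of adeles of $\Q$. The most direct way to let both vary is to give them the same conductor $q$. Their central characters then restrict on $\widehat\Z^\times$ to Dirichlet characters $\chi_\pi,\chi_\sigma$ modulo $q$. We assume that
\begin{equation}\label{hyp}
\pi\text{ and }\sigma\text{ have conductor }q,\quad\text{and}\quad\omega:=\chi_\pi\chi_\sigma\text{ is primitive modulo }q.
\end{equation}
For prime $q$ the second condition only says that $\chi_\sigma\neq\overline{\chi_\pi}$. Under \eqref{hyp} the conductor of $\pi\times\sigma$ is $q^{2n}$ (Lemma \ref{local}), the largest value allowed by the inequality of Bushnell and Henniart \cite{BH97}. The convexity bound is therefore $q^{n/2+\eps}$.

Call a representation $\tau$ of $\GL_r(\A)$ \emph{$B$-bounded} if $\tau_\infty$ has an $\mathrm O(r)$-fixed vector and $L(s,\tau_\infty)=\prod_i\Gamma_\R(s+\mu_i)$ with all $|\mu_i|\leq B$.

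\begin{theorem}\label{thm1}
Let $n\geq2$. Let $\pi$ and $\sigma$ be $B$-bounded unitary cuspidal automorphic representations of $\GL_{n+1}(\A)$ and $\GL_n(\A)$ satisfying \eqref{hyp}. Then
\begin{equation}\label{main}
L(1/2,\pi\times\sigma)\ll_{n,B,\eps}q^{n/2-\delta_n+\eps},\qquad\delta_n=\frac1{144(n+1)^2(2n+5)}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
The bound \eqref{main} holds for all unitary cuspidal $\pi,\sigma$ satisfying \eqref{hyp}, with an implied constant depending only on $\pi_\infty$, $\sigma_\infty$ and $\eps$.
\end{theorem}

Theorem \ref{thm2} covers, for example, cohomological representations of fixed weight. Twisting $\sigma$ by $|\det|^{it}$ gives both theorems at any fixed point of the critical line.

To our knowledge no power saving was known for this family for any $n\geq2$. Two features separate it from the higher rank families above.
\begin{itemize}
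\item The level may be prime, so that the ramification is tame.
\item If $\chi_\pi$ and $\chi_\sigma$ are primitive, then at each $p\mid q$ exactly $n(n-1)$ of the $n(n+1)$ characters in the parameter of $\pi_p\times\sigma_p$ are unramified. The conductor thus drops from $q^{n(n+1)}$ to $q^{2n}$.
\end{itemize}

\begin{remark}
We bound the $L$-function through a period, as in \cite{Ven10, MV10}, and we amplify, as in \cite{DFI93, IS95}. The principle that the translates of a $\GL(n)$-period are nearly orthogonal underlies \cite{Nel23, Mar23, HN23}. Here the orthogonality comes from complete character sums, as it does for $n=1$ in the work of Bykovski\u\i\ \cite{Byk96}. Our test vector at $q$ is of the kind used by Booker, Krishnamurthy and Lee \cite{BKL20}. The proof is outlined in \S\ref{sketch}. We have not optimized $\delta_n$, and we do not claim polynomial dependence on the archimedean parameters.
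\end{remark}

\paragraph*{\bf Notation}
We put $N=n+1$. The small number $\eps>0$ may change from line to line, and implied constants may depend on $n,B,\eps$. The standard column vectors are $\be_i$. The symbol $|\cdot|$ denotes the Euclidean norm of a real vector, and $\|\cdot\|$ the Frobenius norm of a real matrix. We write $\E$ for the average over a finite set. Functions on $(\Z/q\Z)^N$ carry the inner product $\langle F,F'\rangle=\E_yF(y)\overline{F'(y)}$.

The number of primitive vectors in $(\Z/q\Z)^r$ is $\nu_r(q)$. Thus $\nu_r(q)\asymp q^r$ for $r\geq2$, and $\nu_1(q)\gg q^{1-\eps}$. Let $\psi=\psi_\infty\psi_f$ be the standard character of $\Q\backslash\A$, and put $e_q(x)=\psi_f(x/q)$ for $x\in\widehat\Z$. This is a primitive additive character modulo $q$.

\section{Preliminaries}

\subsection{Newforms on $\GL(r)$}
Let $r\geq2$, and let $U_r\subset\GL_r$ be the upper triangular unipotent subgroup. Haar measures give volume one to $\GL_r(\Z_p)$ and $U_r(\Z_p)$. Let $K_1(q)\subset\GL_r(\widehat\Z)$ consist of the matrices with last row congruent to $(0,\dots,0,1)$ modulo $q$.

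Let $\tau$ be a $B$-bounded unitary cuspidal representation of $\GL_r(\A)$ of conductor $q$. It has no nonzero $K_1(q')$-fixed vector for a proper divisor $q'$ of $q$ \cite{JPSS81}. Its newform $\varphi_\tau$ is $K_1(q)$-fixed and has Whittaker function $\prod_vW_{\tau,v}$, with $W_{\tau,p}(1)=1$ and $W_{\tau,\infty}$ spherical. We take Whittaker functions with respect to $\psi$ for $\pi$ and $\overline\psi$ for $\sigma$.

Write $L(s,\tau_p)=\prod_{i\leq r}(1-\alpha_ip^{-s})^{-1}$. If $p\mid q$, at least one $\alpha_i$ is zero. For $\lambda\in\Z^{r-1}$ put $p^\lambda=\diag(p^{\lambda_i})$. Shintani's formula and its extension to newvectors \cite{Mat13, Miy14} state that
\begin{equation}\label{shintani}
W_{\tau,p}(\diag(p^\lambda,1))=\delta_r^{1/2}(\diag(p^\lambda,1))\,s_\lambda(\alpha)\qquad(\lambda_1\geq\dots\geq\lambda_{r-1}\geq0),
\end{equation}
and that the value is zero for other $\lambda$. In this formula $\delta_r$ is the modulus character of the Borel subgroup and $s_\lambda$ is the Schur polynomial. We will use Cauchy's identity $\sum_\lambda s_\lambda(x)s_\lambda(y)=\prod_{i,j}(1-x_iy_j)^{-1}$.

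By \cite{LRS99, MS04}, for every prime $p$,
\begin{equation}\label{LRS}
|\alpha_i|\leq p^{\theta_r},\qquad|\Re\mu_i|\leq\theta_r,\qquad\theta_r=\tfrac12-\tfrac1{r^2+1}.
\end{equation}
If $p\nmid q$, the $\alpha_i^{-1}$ obey the same bound and $|\prod\alpha_i|=1$. By Xiannan Li \cite{Li10},
\begin{equation}\label{Li}
\prod_{p\nmid q}L(1+\eps,\tau_p\times\widetilde\tau_p)\leq L(1+\eps,\tau\times\widetilde\tau)\ll q^\eps.
\end{equation}

\subsection{Rankin--Selberg $L$-functions}
We refer to \cite{Cog04} for the theory of Jacquet, Piatetski-Shapiro and Shalika. Put $G=\GL_N$, with centre $Z$. Embed $H=\GL_n$ in $G$ by $h\mapsto\diag(h,1)$, and put $[H]=H(\Q)\backslash H(\A)$. If $\varphi\in\pi$ and $\varphi'\in\sigma$ have Whittaker functions $\prod W_v$ and $\prod W_v'$, then for large $\Re s$
\begin{equation}\label{JPSS}
\int_{[H]}\varphi(h)\varphi'(h)|\det h|^{s-\frac12}dh=\prod_v\int_{U_n(\Q_v)\backslash H(\Q_v)}W_v(h)W'_v(h)|\det h|_v^{s-\frac12}dh.
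\end{equation}
The left side converges absolutely for every $s$. We normalize the spherical Whittaker functions and the measures at infinity so that Stade's formulas \cite{Sta01, Sta02} take the following form. The factor at infinity in \eqref{JPSS} for $W_{\pi,\infty},W_{\sigma,\infty}$ is $L(s,\pi_\infty\times\sigma_\infty)$, and
\begin{equation}\label{stade}
\int_{U_r(\R)\backslash\GL_r(\R)}|W_{\tau,\infty}(g)|^2e^{-\pi|{}^t\be_rg|^2}|\det g|^sdg\asymp L(s,\tau_\infty\times\widetilde\tau_\infty)\ll1\qquad(1\leq s\leq2).
\end{equation}
The last bound uses \eqref{LRS}. From now on $\alpha_i$ and $\beta_j$ denote the local roots of $\pi$ and $\sigma$.

\begin{lemma}\label{local}
Under \eqref{hyp}, the conductor of $\pi\times\sigma$ is $q^{2n}$, and for every prime $p$
\[
L(s,\pi_p\times\sigma_p)=\prod_{i,j}(1-\alpha_i\beta_jp^{-s})^{-1}.
\]
\end{lemma}

\begin{proof}
Let $p^k\,\|\,q$ with $k\geq1$. We use Weil--Deligne parameters, and write $a(\cdot)$ for the conductor exponent. An indecomposable parameter $\rho$ satisfies $a(\det\rho)\leq a(\rho)/\dim\rho$.

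Since $\omega$ is primitive, one of the parameters of $\pi_p,\sigma_p$ has a determinant of exponent $k$. Call it $\rho_1$, and call the other $\rho_2$. As $a(\rho_1)=k$, it follows that $\rho_1$ is the sum of one character $\eta$ of exponent $k$ and of unramified characters.

Let $\rho$ be an indecomposable summand of $\rho_2$. If $a(\rho)/\dim\rho<k$, then $\rho$ is trivial on the last ramification group on which $\eta$ is nontrivial. Otherwise $\rho$ is a character of exponent $k$. It is then the only ramified summand of $\rho_2$, so $\rho\eta$ agrees with $\omega$ on $\Z_p^\times$. In both cases $L(s,\rho\otimes\eta)=1$ and $a(\rho\otimes\eta)=k\dim\rho$.

Thus only the unramified summands of $\rho_1$ contribute to $L(s,\rho_1\otimes\rho_2)$, which gives the stated formula. Also $a(\rho_1\otimes\rho_2)=k\dim\rho_2+k(\dim\rho_1-1)=2nk$.
\end{proof}

The function $\Lambda(s)=L(s,\pi_\infty\times\sigma_\infty)L(s,\pi\times\sigma)$ is entire. Lemma \ref{local}, Cauchy's identity, Cauchy's inequality, \eqref{LRS} and \eqref{Li} give $L(1+\eps+it,\pi\times\sigma)\ll q^\eps$. By the functional equation and Stirling's formula,
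\begin{equation}\label{edge}
q^{n(s-1/2)}\Lambda(s)\ll q^{n/2+O(\eps)}e^{-|\Im s|}\qquad\text{for }\Re s\in\{-\eps,1+\eps\}.
\end{equation}
Since $1/\Gamma$ is entire, we also have $L(1/2,\pi\times\sigma)\ll|\Lambda(1/2)|$.

\subsection{Mass estimates}
Put $\X_r=\SL_r(\Z)\backslash\SL_r(\R)$. For a cusp form $\varphi$ on $\GL_r(\A)$ put $\|\varphi\|^2=\int_{\X_r}\int_{\GL_r(\widehat\Z)}|\varphi(gk)|^2dk\,dg$.

\begin{lemma}\label{mass}
Let $\tau$ be as above. Let $\varphi\in\tau$ be a pure tensor with $\|\varphi\|=\|\varphi_\tau\|$, spherical at infinity and fixed by the principal congruence subgroup of level $q$. Let $\Phi\geq0$ be a function on $(\Z/q\Z)^r$, and let $\varrho>0$. Then
\begin{equation}\label{massrow}
\int_{\X_r}\int_{\GL_r(\widehat\Z)}|\varphi(gk)|^2\sum_{0<|\eta g|\leq\varrho}\Phi(\eta k)\,dk\,dg\ll q^\eps\varrho^{r(1+\eps)}\,\E\Phi,
\end{equation}
where $\eta$ runs over integral rows. The same bound holds for the sum of $\Phi(k^{-1}w)$ over integral columns $w$ with $0<|g^{-1}w|\leq\varrho$. Moreover $\|\varphi_\tau\|\ll q^\eps$.
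\end{lemma}

\begin{proof}
Write the Whittaker function of $\varphi$ as $\prod W_v$, with $W_v=W_{\tau,v}$ for $v\nmid q$. By Bernstein \cite{Ber84}, the norm
\[
\|W_p\|^2=\int_{U_{r-1}(\Q_p)\backslash\GL_{r-1}(\Q_p)}|W_p(\diag(h,1))|^2dh
\]
is $\GL_r(\Q_p)$-invariant. Invariant norms are unique up to scalars. Hence \eqref{shintani} and \eqref{LRS} give
\[
\prod_{p\mid q}\|W_p\|^2=\prod_{p\mid q}\|W_{\tau,p}\|^2\leq\prod_{p\mid q}(1-p^{2\theta_r-1})^{-r^2}\ll q^\eps.
\]

By linearity we may assume that $\Phi$ factors over primes. View it as a function $\prod_p\Phi_p$ supported on $\widehat\Z^r$, and put $\Phi_\infty(x)=e^{-\pi|x|^2}$. Let $J(\varrho)$ be the left side of \eqref{massrow} with the cutoff replaced by the weight $e^{-\pi|\eta g|^2/\varrho^2}$, still omitting $\eta=0$. For $s>1$, Rankin--Selberg unfolding \cite[\S4]{JS81} gives
\[
\int_0^\infty J(\varrho)\varrho^{-rs}\frac{d\varrho}\varrho=c_r\prod_vJ_v(s),\qquad J_v(s)=\int_{U_r\backslash\GL_r}|W_v(g)|^2\Phi_v({}^t\be_rg)|\det g|_v^sdg.
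\]
Take $s=1+\eps$. The places $v\nmid q$ contribute $O(q^\eps)$, by \eqref{Li} and \eqref{stade}.

For $p\mid q$, the Iwasawa decomposition and the invariance of the norm give
\[
J_p(1)=(1-p^{-r})^{-1}\|W_p\|^2\int\Phi_p.
\]
If $g=u\diag(a_i)k$ lies in the support of the integrand, then $|a_r|_p\leq1$ and $|a_i/a_{i+1}|_p\leq|q|_p^{-1}$, because $W_p$ has principal level $q$. Therefore $J_p(1+\eps)\leq|q|_p^{-r^2\eps}J_p(1)$.

Since $J$ is increasing, \eqref{massrow} follows. For columns, apply the same argument to $g\mapsto\varphi({}^tg^{-1})$. This form lies in $\widetilde\tau$ and has the same norm as the newform $\overline{\varphi_\tau}$ of $\widetilde\tau$. The last assertion follows from \eqref{massrow} with $\Phi=1$ and $\varrho=\sqrt r$, since the sum is then nonempty by Minkowski's theorem.
\end{proof}

\subsection{Character sums}
We use Weil's bound in the following form \cite[Chapter II]{Sch76}. Let $\chi$ be a nontrivial character modulo $p$, and let $f$ be a rational function of bounded degree. Then $\sum_r\chi(f(r))e_p(ar)\ll p^{1/2}$ if $p\nmid a$ or if $f$ has a simple zero.

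\begin{lemma}\label{char}
Let $\omega$ be primitive modulo $q$. Let $x,y,a,b,b',m,m'$ be integers with $(mm',q)=1$, and put $\Delta=mm'-bb'$.
\begin{enumerate}[label=(\roman*)]
\item We have $|\E_{r\bmod q}\,\omega(r)\overline\omega(r+a)|\leq(a,q)/q$.
\item If $(b',q)=1$, then $\E_{r\bmod q}\,\omega(x+mr)\overline\omega(y+b'r)e_q(ar)\ll q^{-1/6+\eps}(a,q)^{1/2}$.
\item The $q\times q$ matrix $\mathcal K(r,r')=\omega(x+mr+br')\overline\omega(y+b'r+m'r')$ has operator norm
\[
\|\mathcal K\|_{\mathrm{op}}\ll q^{1-1/12+\eps}(b\Delta,q)^{1/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding in Gauss sums shows that the average in (i) is $q^{-1}$ times the Ramanujan sum $c_q(a)$. This proves (i).

By the Chinese remainder theorem, it suffices to prove (ii) and (iii) for $q=p^k$, with absolute constants and $\eps=0$. For (iii), Schur's test gives $q^{-2}\|\mathcal K\|_{\mathrm{op}}^2\leq\max_r\E_h|C(r,h)|$, where
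\[
C(r,h)=\E_{r'}\,\omega(X+mh)\overline\omega(X)\overline\omega(Y+b'h)\omega(Y),
\]
with $X=x+mr+br'$ and $Y=y+b'r+m'r'$.

\emph{The case $k=1$.} Part (ii) is Weil's bound if $p\nmid a$, and is trivial otherwise. Part (iii) is trivial if $p\mid b\Delta$. Otherwise, for fixed $r$, the root in $r'$ of $X+mh$ coincides with that of each of $X$, $Y$, $Y+b'h$ for exactly one $h$. Hence $C(r,h)\ll p^{-1/2}$ for all but three values of $h$, which suffices.

\emph{The case $k\geq2$.} Put $t=\lfloor k/2\rfloor\geq k/3$. Then $\omega(1+p^{k-t}z)=e_{p^t}(cz)$ for some $c$ prime to $p$. An integral polynomial $Ar^2+A'r+A''$ vanishes modulo $p^t$ on a set of residues of density
\begin{equation}\label{roots}
\leq2p^{-t/2}(A,p^t)^{1/2},
\end{equation}
as one sees by factoring it over $\overline\Q_p$.

In (ii), replace $r$ by $r+p^{k-t}z$ and average over $z$. Only those $r$ survive for which
\[
c\big(m(y+b'r)-b'(x+mr)\big)+a(x+mr)(y+b'r)\equiv0\pmod{p^t}.
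\]
The leading coefficient is $amb'$, so \eqref{roots} gives (ii).

The same shift of $r'$ restricts $C(r,h)$ to the solutions of
\[
h\big(m'b'X(X+mh)-mbY(Y+b'h)\big)\equiv0\pmod{p^t}.
\]
The coefficient of $r'^2$ is $-hbm'\Delta$. Hence $C(r,h)\ll p^{-t/2}(hb\Delta,p^t)^{1/2}$. Since $\E_h(h,p^t)^{1/2}\ll1$, this proves (iii).
\end{proof}

\subsection{Lattice points}
For $g\in\SL_N(\R)$, the rows $\xi g$ and the columns $g^{-1}v$, with $\xi,v$ integral, form dual lattices. Let $\hgt(g)$ be the maximum of $1$ and the reciprocals of the lengths of their nonzero vectors.

\begin{lemma}\label{count}
For $R\geq1$, the number of integral pairs $(v,\xi)$ with $|g^{-1}v|\leq R$, $|\xi g|\leq R$ and $\xi v\neq0$ is $\ll R^{2N+2}\hgt(g)^{N-1}$.
\end{lemma}

\begin{proof}
Let $\lambda_1\leq\dots\leq\lambda_N$ be the successive minima of the row lattice, attained at independent vectors $\xi_ig$. By the theorems of Minkowski and Mahler, $\prod\lambda_i\asymp1$ and the minima of the dual lattice are $\asymp\lambda_i^{-1}$. In particular $\lambda_i^{\pm1}\ll\hgt(g)$. The number of pairs is
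\[
\ll\prod_i(1+R/\lambda_i)(1+R\lambda_i)\ll R^{2N}A_-A_+,\qquad A_-=\prod_{\lambda_i<1}\lambda_i^{-1},\quad A_+=\prod_{\lambda_i\geq1}\lambda_i,
\]
and $A_-\asymp A_+$.

Suppose that a pair exists. Then $\xi$ is in the span of the $\xi_i$ with $\lambda_i\leq R$, so $\xi_iv$ is a nonzero integer for one such $i$. Thus $R^{-1}\leq\lambda_i\leq R$. One of the products $A_\pm$ involves at most $(N-1)/2$ of the other indices. Hence $A_-\asymp A_+\ll R\hgt(g)^{(N-1)/2}$.
\end{proof}

\subsection{Initial setup and outline of the proof}
\subsubsection{A vector-valued form}
Put $K=G(\widehat\Z)$ and $\X=\X_N$. Let $d_q=\diag(q,\dots,q,1)\in G(\A_f)$ and $\varphi(g)=\varphi_\pi(gd_q)$. This form is fixed by
\[
d_qK_1(q)d_q^{-1}=\{k\in K:k\be_N\equiv\be_N\bmod q\}.
\]
For $g\in G(\A)$ we may therefore define a function $F_g$ on columns $y\in(\Z/q\Z)^N$ by
\[
F_g(k\be_N)=\varphi(gk)\quad(k\in K),\qquad F_g(y)=0\quad\text{if $y$ is not primitive}.
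\]
For $\gamma\in G(\Q)$, $k\in K$ and $t\in(\Z/q\Z)^\times$ we have
\begin{equation}\label{equiv}
F_{\gamma gk}(y)=F_g(ky),\qquad F_g(ty)=\chi_\pi(t)F_g(y),\qquad\|F_g\|^2\asymp\int_K|\varphi(gk)|^2dk.
\end{equation}

Let $\fe=v\xi/m$ be an idempotent matrix modulo $q$, where $v$ is a column, $\xi$ is a row, and $\xi v=m$ is a unit. The map $t\mapsto1+(t-1)\fe$ is a homomorphism from $(\Z/q\Z)^\times$ to $G(\Z/q\Z)$. So
\[
P_\fe F(y)=\E_{t\in(\Z/q\Z)^\times}\,\overline\omega(t)F(y+(t-1)\fe y)
\]
defines an orthogonal projection. Since $\omega$ is primitive, $P_\fe F(y)=0$ when $\xi y$ is not a unit. Hence there is a unique function $A$ with
\begin{equation}\label{shape}
P_\fe F(y)=\omega(\xi y)A(y),\qquad A(y+v)=A(y),\qquad\text{and then}\quad\|A\|^2=\frac q{\nu_1(q)}\|P_\fe F\|^2.
\end{equation}
We write $\fe_0=\diag(0,\dots,0,1)$.

Let $1\leq T\leq q$ be a parameter, and put
\begin{equation}\label{param}
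M=(2T)^N,\qquad X=\tfrac12M^{2N},\qquad R=2M^3.
\end{equation}
From now on $\ell$ is a prime in $(T,2T]$ not dividing $q$, and $m=\ell^j$ with $1\leq j\leq N$. Thus $m\leq M$. Put $u(x)=\left(\begin{smallmatrix}1_n&x\\0&1\end{smallmatrix}\right)$, and let $u_m$ be the element $u(\be_1/m)$ of $G(\Q_\ell)\subset G(\A)$.

\subsubsection{Sketch of the proof}\label{sketch}
In this sketch we take $q$ prime and ignore the cusps. We write $L(1/2,\pi\times\sigma)$ as a period over the orbit $[H]u_m$. An explicit local computation shows that, for each $\ell$, some $m=\ell^j$ satisfies
\[
|L(1/2,\pi\times\sigma)|^2\lesssim q^n\cdot m^n\int_{[H]}\|P_{\fe_0}F_{hu_m}\|^2dh.
\]
The projection $P_{\fe_0}$ records the central character of $\sigma$. Discarding it would lose all of the saving.

Next we thicken the orbits and sum over $\ell$. This gives
\[
T\,|L(1/2,\pi\times\sigma)|^2\lesssim q^n\int_\X\sum_\fe\|P_\fe F_g\|^2dg,
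\]
where $\fe$ runs over $T^{O(1)}$ distinct rational idempotents of rank one. If the vectors $P_\fe F_g$ were orthogonal, Bessel's inequality would bound the integral by $O(q^\eps)$, and we would save $T$.

By \eqref{shape}, their inner products reduce to character sums in two variables, whatever the value of $n$. These sums cancel, except on a hyperplane of small height in the variable $y$ or in the Fourier dual variable. Lemma \ref{mass} shows that $F_g$ has little mass on such hyperplanes. We can therefore take $T$ to be a small power of $q$.

\section{Application of the Rankin--Selberg integral}

For $h\in H(\A)$ define
\[
\Phi_m(h)=\E_{x\in(\Z/q\Z)^n}\,e_q(-x_n)F_{hu_m}(x,1),\qquad I_m(s)=\int_{[H]}\Phi_m(h)\varphi_\sigma(h)|\det h|^{s-1/2}dh.
\]

\begin{proposition}\label{integral}
There is a constant $c_q$ of modulus one such that
\[
I_m(s)=c_q\,\nu_n(q)^{-1}q^{n(s-1/2)}z_m(s)\Lambda(s),
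\]
where
\[
z_m(s)=\frac1{L(s,\pi_\ell\times\sigma_\ell)}\int_{U_n(\Q_\ell)\backslash H(\Q_\ell)}\psi_\ell(h_{n1}/m)W_{\pi,\ell}(h)W_{\sigma,\ell}(h)|\det h|_\ell^{s-1/2}dh.
\]
\end{proposition}

\begin{proof}
The function $\Phi_m$ is the restriction to $H(\A)$ of the pure tensor
\[
g\longmapsto\int_{\widehat\Z^n}\psi_f(-x_n/q)\,\varphi_\pi(gu_mu(x)d_q)\,dx,
\]
so \eqref{JPSS} applies. Note that $hu(x)=u(hx)h$. The factor at $\ell$ is therefore the integral defining $z_m(s)$. The factors at the other places $v\nmid q$ are $L(s,\pi_v\times\sigma_v)$.

At $p\mid q$, the value at $h$ of the Whittaker function of this vector is
\[
W_{\pi,p}(qh)\int_{\Z_p^n}\psi_p\big({}^t\be_nhx-x_n/q\big)dx=W_{\pi,p}(qh)\,\one\big[{}^t\be_n(qh)\in{}^t\be_n+q\Z_p^n\big],
\]
where the product $qh$ is taken in $H$. We replace $h$ by $h/q$. This produces $|q|_p^{-n(s-1/2)}$ and a value of the central character of $\sigma_p$.

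Now write $h=p^\lambda k$ with $k\in H(\Z_p)$. The condition on the last row says that $\lambda_n=0$ and $k\in K_1(q)_p$. By \eqref{shintani}, the remaining integral equals
\[
\vol(K_1(q)_p)\sum_{\lambda_1\geq\dots\geq\lambda_n=0}s_\lambda(\alpha)s_\lambda(\beta)p^{-s|\lambda|}.
\]
At most $n-1$ of the $\beta_j$ are nonzero, so this is the complete sum in Cauchy's identity. By Lemma \ref{local} the sum equals $L(s,\pi_p\times\sigma_p)$. The product of the volumes is $\nu_n(q)^{-1}$.
\end{proof}

\section{The amplifier}

\begin{lemma}\label{amp}
The function $z_m(s)$ is entire, and $z_m(s)\ll m$ for $\Re s\in\{-\eps,1+\eps\}$. For every $\ell$ there is $m_\ell\in\{\ell,\ell^2,\dots,\ell^N\}$ with
\[
|z_{m_\ell}(1/2)|\gg m_\ell^{-n/2}.
\]
\end{lemma}

\begin{proof}
Let $m=\ell^j$, let $\alpha,\beta$ be the local roots at $\ell$, and put $\beta'=\beta\ell^{-s}$. Take $\Re s$ large at first. The last row of $k\in H(\Z_\ell)$ is uniformly distributed among primitive vectors. Hence
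\[
\int_{H(\Z_\ell)}\psi_\ell(\ell^{\lambda_n-j}k_{n1})\,dk=\begin{cases}1&\lambda_n\geq j,\\-(\ell^n-1)^{-1}&\lambda_n=j-1,\\0&\lambda_n<j-1.\end{cases}
\]
Shintani's formula then gives
\begin{equation}\label{zU}
(1-\ell^{-n})z_m(s)=V_j-\ell^{-n}V_{j-1},\qquad V_j=\frac1{L(s,\pi_\ell\times\sigma_\ell)}\sum_{\lambda_1\geq\dots\geq\lambda_n\geq j}s_\lambda(\alpha)s_\lambda(\beta').
\end{equation}

We evaluate $V_j$ for $j\geq0$. By continuity we may suppose that the $\alpha_i$ are distinct. Write $\lambda=\mu+(j,\dots,j)$, and let $\alpha^{(i)}$ be $\alpha$ with its $i$th entry removed. Then $s_\lambda(\beta')=(\prod\beta')^js_\mu(\beta')$. Expanding the bialternant formula along its last column gives
\[
s_\lambda(\alpha)=\Big(\prod\alpha\Big)^j\sum_{i=1}^N\frac{\alpha_i^{-j}s_\mu(\alpha^{(i)})}{\prod_{k\neq i}(1-\alpha_i/\alpha_k)}.
\]
We sum over $\mu$ by Cauchy's identity. With $\zeta=\prod\alpha\prod\beta$, which has modulus one, we get
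\[
V_j=\zeta^j\ell^{-njs}\sum_{i=1}^N\alpha_i^{-j}\frac{\prod_k(1-\alpha_i\beta'_k)}{\prod_{k\neq i}(1-\alpha_i/\alpha_k)}.
\]
By partial fractions, the sum over $i$ is the coefficient of $x^j$ in $\prod_k(1-\beta'_kx)/\prod_i(1-x/\alpha_i)$. So \eqref{zU} becomes
\begin{equation}\label{gen}
z_m(s)=\frac{\zeta^jm^{-ns}}{1-\ell^{-n}}\,r_j(s),\qquad\sum_{j\geq0}r_j(s)x^j=\frac{(1-\overline\zeta\ell^{n(s-1)}x)\prod_{k=1}^n(1-\beta_k\ell^{-s}x)}{\prod_{i=1}^N(1-x/\alpha_i)}.
\end{equation}
Since $|\alpha_i|^{-1},|\beta_k|\leq\ell^{1/2}$, the first two assertions follow.

Now take $s=1/2$. The numerator in \eqref{gen} has coefficients $O(1)$, and its coefficient of $x^N$ has modulus $\ell^{-n}\leq1/4$. The coefficient of $x^N$ in the denominator has modulus one. Suppose that $|r_j(1/2)|\leq c\leq1$ for $1\leq j\leq N$. The denominator is the numerator times $(\sum r_jx^j)^{-1}$, so comparing coefficients of $x^N$ gives $1\leq1/4+O(c)$. Hence $c\gg1$, which proves the last assertion.
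\end{proof}

\section{Cauchy's inequality on $\GL(n)$}

Let $[H]_X$ be the part of $[H]$ where $X^{-1}\leq|\det h|\leq X$, and put
\[
\mathcal M_m=\int_{[H]_X}\|P_{\fe_0}F_{hu_m}\|^2dh.
\]

\begin{proposition}\label{cauchy}
For $m=m_\ell$ we have $|L(1/2,\pi\times\sigma)|^2\ll q^{n+\eps}(m^n\mathcal M_m+T^{-1})$.
\end{proposition}

\begin{proof}
Integrating first over the fibres of $|\det|$, write $I_m(s)=\int_0^\infty i_m(x)x^{s-1/2}\,dx/x$. We apply Mellin inversion on the lines $\Re s=-\eps$ and $\Re s=1+\eps$. Proposition \ref{integral}, Lemma \ref{amp} and \eqref{edge} give
\[
i_m(x)\ll q^{-n/2+\eps}m\min(x,1/x)^{1/2}.
\]
Hence
\begin{equation}\label{trunc}
I_m(1/2)=I_m^\flat+O(q^{-n/2+\eps}mX^{-1/2}),\qquad I_m^\flat=\int_{[H]_X}\Phi_m(h)\varphi_\sigma(h)\,dh.
\end{equation}

Put $\Z_q=\prod_{p\mid q}\Z_p$. The group $H(\Z_q)$ preserves $[H]_X$ and commutes with $u_m$. Replace $h$ by $ht$, where $t\in\Z_q^\times$ is a scalar in $H$. Then $\varphi_\sigma(h)$ is multiplied by $\chi_\sigma(t)$. By \eqref{equiv}, $F_{hu_m}(x,1)$ becomes
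\[
F_{hu_m}(tx,1)=\chi_\pi(t)F_{hu_m}(x,t^{-1}).
\]
Averaging over $t$ gives
\[
I_m^\flat=\int_{[H]_X}\varphi_\sigma(h)\,\E_xe_q(-x_n)A_h(x)\,dh,\qquad A_h(x)=(P_{\fe_0}F_{hu_m})(x,1).
\]

We apply Cauchy's inequality. By Lemma \ref{mass}, the integral of $|\varphi_\sigma|^2$ over $[H]_X$ is $O(q^\eps)$. For $k\in H(\Z_q)$ we have $A_{hk}(x)=A_h(kx)$, and ${}^t\be_nk^{-1}$ is uniformly distributed among primitive rows modulo $q$. So Parseval's identity and \eqref{shape} give
\[
\int_{H(\Z_q)}\big|\E_xe_q(-x_n)A_{hk}(x)\big|^2dk\leq\frac{\E_x|A_h(x)|^2}{\nu_n(q)}\ll q^{-n+\eps}\|P_{\fe_0}F_{hu_m}\|^2.
\]
Therefore $|I_m^\flat|^2\ll q^{-n+\eps}\mathcal M_m$.

On the other hand, Proposition \ref{integral} and Lemma \ref{amp} give $L(1/2,\pi\times\sigma)\ll q^nm^{n/2}|I_m(1/2)|$. With \eqref{trunc}, this yields
\[
|L(1/2,\pi\times\sigma)|^2\ll q^{n+\eps}\big(m^n\mathcal M_m+m^{n+2}/X\big).
\]
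Finally $m^{n+2}/X\ll M^{1-N}\leq T^{-1}$.
\end{proof}

\section{Unfolding to $\GL(n+1)$}

For $g\in\SL_N(\R)$, let $\mathcal E_m(g)$ be the set of matrices $\fe=v\xi/m$, where $v$ is a primitive integral column, $\xi$ is a primitive integral row, and
\begin{equation}\label{Em}
\xi v=m,\qquad\|g^{-1}\fe g-\fe_0\|\leq\tfrac14,\qquad|g^{-1}v|\leq R,\qquad|\xi g|\leq R.
\end{equation}
Such a matrix has exact denominator $m$. So these sets are disjoint for different $m$.

\begin{proposition}\label{unfold}
We have
\[
m^n\mathcal M_m\ll\int_\X\sum_{\fe\in\mathcal E_m(g)}\|P_\fe F_g\|^2dg.
\]
\end{proposition}

\begin{proof}
For $g\in G(\A)$ put $\fe(g)=g^{-1}\fe_0g$ and $D(g)=|\det g|\,|{}^t\be_Ng|_\A^{-N}$. Here $|\cdot|_\A$ is the product of the Euclidean norm at infinity and the maximum norms at the primes. Define $\Psi(g)=\|P_{\fe(g)}F_g\|^2$ if the following three conditions hold, and $\Psi(g)=0$ otherwise:
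\begin{enumerate}[label=(\alph*)]
\item $\|\fe(g)_\infty-\fe_0\|\leq1/4$;
\item the finite part of $\fe(g)$ is $K$-conjugate to $u_m^{-1}\fe_0u_m$;
\item $(2X)^{-1}\leq D(g)\leq2X$.
\end{enumerate}
Condition (b) allows us to reduce $\fe(g)$ modulo $q$. By \eqref{equiv}, $\Psi$ is left invariant under $Z(\A)H(\Q)$ and right invariant under $K$. We compare both sides of the proposition with
\[
\mathcal I=\int_{Z(\A)H(\Q)\backslash G(\A)}\Psi(g)\,dg.
\]

\emph{Lower bound for $\mathcal I$.} Fix a small compact neighbourhood $\mathcal U$ of the identity in $\SL_N(\R)$. For $h\in[H]_X$ and $b\in\mathcal U$, the element $hu_mb$ satisfies (a)--(c), since $D(hu_mb)=|\det h|\,|{}^t\be_Nb|^{-N}$.

For every $y$, the function $b\mapsto(P_{\fe_0}F_{hu_mb})(y)$ is a Laplace eigenfunction on $\SL_N(\R)/\mathrm{SO}(N)$ with eigenvalue $O(1)$. The interior elliptic estimate gives
\begin{equation}\label{mean}
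\|P_{\fe_0}F_{hu_m}\|^2\ll\int_{\mathcal U}\|P_{\fe_0}F_{hu_mb}\|^2db.
\end{equation}
Let $\Omega$ be the image of $\mathcal Uu_mK$ in $Z(\A)\backslash G(\A)$, and put $\vartheta(b)=\int_{[H]}\Psi(hb)\,dh$. The function $\vartheta$ is left $H(\A)$-invariant, and its integral over $Z(\A)H(\A)\backslash G(\A)$ is $\mathcal I$. Hence
\[
\mathcal M_m\ll\int_\Omega\vartheta(b)\,db\leq\mathcal I\,\sup_b\vol\{h\in H(\A):hb\in\Omega\}\leq\mathcal I\,\vol\big(H(\A)\cap\Omega\Omega^{-1}\big).
\]
The last volume factors over places. The factor at infinity is $O(1)$, and the factors at $p\neq\ell$ are $1$. At $\ell$, the matrix
\[
u_m^{-1}hu_m=\begin{pmatrix}h&(h-1)\be_1/m\\0&1\end{pmatrix}
\]
lies in $Z(\Q_\ell)G(\Z_\ell)$ exactly when $h\in H(\Z_\ell)$ and $h\be_1\equiv\be_1\bmod m$. This set has volume $\nu_n(m)^{-1}$. Thus $m^n\mathcal M_m\ll\mathcal I$.

\emph{Upper bound for $\mathcal I$.} Since $G(\A)=Z(\R)G(\Q)\SL_N(\R)K$, we have
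\[
\mathcal I\asymp\int_\X\sum_{\gamma\in Z(\Q)H(\Q)\backslash G(\Q)}\Psi(\gamma g)\,dg.
\]
The centralizer of $\fe_0$ is $ZH$, so distinct cosets give distinct rational idempotents $\fe=\gamma^{-1}\fe_0\gamma$.

Suppose that $\Psi(\gamma g)\neq0$. Then $\Psi(\gamma g)=\|P_\fe F_g\|^2$. At $\ell$ we have $u_m^{-1}\fe_0u_m=(\be_N-\be_1/m)\,{}^t\be_N$. So (b) shows that $m\fe$ is a primitive integral matrix of rank one and trace $m$. Write it as $v\xi$.

The row ${}^t\be_N\gamma$ is proportional to $\xi$, so $D(\gamma g)=|\xi g|^{-N}$. Now (c) and \eqref{param} give $M^{-2}\leq|\xi g|\leq M^2$. By (a), $|g^{-1}v|\,|\xi g|=m\|g^{-1}\fe g\|\leq2M$. Hence $|g^{-1}v|\leq R$, and $\fe\in\mathcal E_m(g)$.
\end{proof}

\section{Almost orthogonality and final estimates}

Put
\[
\mathcal E(g)=\bigsqcup_\ell\mathcal E_{m_\ell}(g),\qquad S(g)=\sum_{\fe\in\mathcal E(g)}\|P_\fe F_g\|^2.
\]

\subsection{Mass on hyperplanes}
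For rows $\zeta$ modulo $q$, let $\widehat F(\zeta)=q^{N/2}\E_yF(y)e_q(-\zeta y)$, so that $\|\widehat F\|=\|F\|$. For $d\mid q$, an integral row $\eta$ and an integral column $w$, define two orthogonal projections. The first, $Q_{\eta,d}$, multiplies $F(y)$ by $\one[d\mid\eta y]$. The second, $Q'_{w,d}$, multiplies $\widehat F(\zeta)$ by $\one[d\mid\zeta w]$. Put
\[
\Theta(g)=\sum_{d\mid q}d^{1/2}\Big(\sum_{0<|\eta g|\leq R^2}\|Q_{\eta,d}F_g\|^2+\sum_{0<|g^{-1}w|\leq R^2}\|Q'_{w,d}F_g\|^2\Big).
\]

\begin{lemma}\label{theta}
For $Y\geq1$ we have
\[
\int_{\hgt(g)\geq Y}\|F_g\|^2dg\ll q^\eps Y^{-N},\qquad\int_\X\Theta(g)\,dg\ll q^\eps R^{2N}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{mass} applies to $\varphi$. Its last assertion gives the first bound for $Y=1$. For $Y>1$, take $\Phi=1$ and $\varrho=1/Y$, for both rows and columns.

Next,
\[
\|Q_{\eta,d}F_g\|^2\asymp\int_K|\varphi(gk)|^2\,\one[d\mid\eta k\be_N]\,dk.
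\]
The condition that $d$ divides the last coordinate has density $1/d$. So for each $d$, the sum over $\eta$ has integral $\ll q^\eps R^{2N}/d$.

For the sum over $w$, we first show that $\widehat F_g$ is supported on primitive rows. Let $p\mid q$. The group $\{k\in K:k\be_N\equiv\be_N\bmod q/p\}$ is conjugate to $K_1(q/p)$. Since $\pi$ has conductor $q$, the average of $\varphi$ over this group is zero. Thus $F_g$ sums to zero on every residue class modulo $q/p$. It follows that $\widehat F_g(\zeta)=0$ when $p\mid\zeta$.

Now put $\varphi^\sharp(g)=\widehat F_g({}^t\be_N)$. This is a constant multiple of $\int_Ke_q(-k_{NN})\varphi(gk)\,dk$. So it is a pure tensor in $\pi$, spherical at infinity and of principal level $q$. It satisfies $\varphi^\sharp(gk)=\widehat F_g({}^t\be_Nk^{-1})$. The support property and Parseval's identity give $\|\varphi^\sharp\|=\|\varphi\|$ and
\[
\|Q'_{w,d}F_g\|^2\asymp\int_K|\varphi^\sharp(gk)|^2\,\one[d\mid{}^t\be_Nk^{-1}w]\,dk.
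\]
By the column version of Lemma \ref{mass}, the sum over $w$ also has integral $\ll q^\eps R^{2N}/d$. Summing over $d$ completes the proof.
\end{proof}

\subsection{The off-diagonal terms}

\begin{lemma}\label{off}
For distinct $\fe,\fe'\in\mathcal E(g)$ we have
\[
\langle P_\fe F_g,P_{\fe'}F_g\rangle\ll q^{-1/12+\eps}\big(R\|F_g\|^2+\Theta(g)\big).
\]
\end{lemma}

\begin{proof}
Write $F=F_g$, $\fe=v\xi/m$ and $\fe'=v'\xi'/m'$. Put
\[
b=\xi v',\qquad b'=\xi'v,\qquad\Delta=mm'-bb',\qquad w=mv'-bv,\qquad\eta=m\xi'-b'\xi.
\]
We have $\operatorname{tr}(\fe\fe')=bb'/(mm')$, and \eqref{Em} gives $|\operatorname{tr}(\fe\fe')-1|\leq9/16$. Hence
\begin{equation}\label{sizes}
0<|b|\leq R^2,\qquad|\Delta|\leq M^2\leq R.
\end{equation}
Also $w=m(1-\fe)v'$ and $\eta=m\xi'(1-\fe)$. The matrix $1-g^{-1}\fe g$ has operator norm at most $2$, so $|g^{-1}w|$ and $|\eta g|$ are at most $2MR\leq R^2$.

As in \eqref{shape}, write $P_\fe F=\omega(\xi y)A(y)$ and $P_{\fe'}F=\omega(\xi'y)A'(y)$. There are three cases.

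\smallskip\noindent\emph{Case 1: $\Delta\neq0$.} Replace $y$ by $y+rv+r'v'$ and average over $r,r'$ modulo $q$. The inner product becomes
\[
\E_y\,\E_{r,r'}\,A(y+r'v')\overline{A'(y+rv)}\;\omega(\xi y+mr+br')\,\overline\omega(\xi'y+b'r+m'r').
\]
Apply Lemma \ref{char}(iii) for each $y$, and then Cauchy's inequality in $y$. By \eqref{sizes}, the result is
\[
\ll q^{-1/12+\eps}|b\Delta|^{1/4}\|A\|\,\|A'\|\ll q^{-1/12+\eps}R\|F\|^2.
\]

\smallskip\noindent\emph{Case 2: $\Delta=0$ and $w\neq0$.} Here $bb'=mm'$, so $b$ and $b'$ are prime to $q$. We have $\xi w=0$ and $\xi'w=\Delta=0$. Therefore translation by $w$ commutes with $P_\fe$ and $P_{\fe'}$.

Decompose $F=\sum_{a\bmod q}F^{(a)}$, where $F^{(a)}(y+w)=e_q(a)F^{(a)}(y)$. The function $F^{(a)}$ is the part of the Fourier expansion of $F$ with $\zeta w\equiv a$. Then
\[
\langle P_\fe F,P_{\fe'}F\rangle=\sum_a\langle P_\fe F^{(a)},P_{\fe'}F^{(a)}\rangle.
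\]
Let $A_a,A'_a$ be attached to $F^{(a)}$ by \eqref{shape}. By uniqueness, they have the same eigenvalue $e_q(a)$ under translation by $w$. Since $v\equiv\overline b(mv'-w)\bmod q$, we get $A'_a(y+rv)=e_q(-a\overline br)A_a'(y)$. Replacing $y$ by $y+rv$, we see that the $a$th term equals
\[
\E_yA_a(y)\overline{A'_a(y)}\;\E_r\,\omega(\xi y+mr)\overline\omega(\xi'y+b'r)e_q(a\overline br).
\]
By Lemma \ref{char}(ii), the total is
\[
\ll q^{-1/6+\eps}\sum_a(a,q)^{1/2}\|F^{(a)}\|^2\leq q^{-1/6+\eps}\sum_{d\mid q}d^{1/2}\|Q'_{w,d}F\|^2\leq q^{-1/6+\eps}\Theta(g).
\]

\smallskip\noindent\emph{Case 3: $w=0$.} Now $v'=\pm v$. Changing the signs of $v'$ and $\xi'$ if necessary, we may assume $v'=v$. Then $\eta=m\xi'-m'\xi$, which is nonzero because $\fe\neq\fe'$. Since $\eta v=0$, the projections $Q_{\eta,d}$ commute with $P_\fe$ and $P_{\fe'}$.

Both $A$ and $A'$ are invariant under translation by $v$. Replacing $y$ by $y+rv$ and using Lemma \ref{char}(i), we bound the inner product by
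\[
\E_y\frac{(\eta y,q)}q|A(y)A'(y)|\leq\sum_{d\mid q}\frac dq\|Q_{\eta,d}A\|\,\|Q_{\eta,d}A'\|\ll q^\eps\sum_{d\mid q}\frac dq\|Q_{\eta,d}F\|^2.
\]
The last step is \eqref{shape} applied to $Q_{\eta,d}F$. The result is $\ll q^{-1/2+\eps}\Theta(g)$.
\end{proof}

\subsection{The integral of $S$}

\begin{proposition}\label{final}
We have
\[
\int_\X S(g)\,dg\ll q^\eps\big(1+q^{-1/12}R^{2N(2N+3)}\big).
\]
\end{proposition}

\begin{proof}
Put $Y=R^{2N+2}$. Lemma \ref{count} gives $|\mathcal E(g)|\ll Y\hgt(g)^{N-1}$.

Where $\hgt(g)\geq Y$, we use the trivial bound $S(g)\leq|\mathcal E(g)|\,\|F_g\|^2$. By Lemma \ref{theta} and a dyadic decomposition, this region contributes
\[
\ll q^\eps Y\sum_{i\geq0}(2^iY)^{N-1}(2^iY)^{-N}\ll q^\eps.
\]

Where $\hgt(g)<Y$, we have $|\mathcal E(g)|\ll Y^N$. Expanding $\|F_g-\sum_\fe P_\fe F_g\|^2\geq0$ gives
\[
S(g)\leq\|F_g\|^2+\sum_{\fe\neq\fe'}|\langle P_\fe F_g,P_{\fe'}F_g\rangle|.
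\]
By Lemmas \ref{theta} and \ref{off}, this region contributes $\ll q^\eps(1+q^{-1/12}Y^{2N}R^{2N})$. Finally $Y^{2N}R^{2N}=R^{2N(2N+3)}$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

By \eqref{param} we have $R\asymp T^{3N}$. We choose
\[
T=q^{1/(72N^2(2N+3))},
\]
so that Proposition \ref{final} gives $\int_\X S(g)\,dg\ll q^\eps$.

For bounded $q$ the theorem follows from the convexity bound, so let $q$ be large. Then there are $\gg T/\log T$ primes $\ell\in(T,2T]$ not dividing $q$. We sum Proposition \ref{cauchy} over these primes and apply Proposition \ref{unfold}. This gives
\[
\frac T{\log T}\,|L(1/2,\pi\times\sigma)|^2\ll q^{n+\eps}\Big(\int_\X S(g)\,dg+1\Big)\ll q^{n+\eps}.
\]
Hence $L(1/2,\pi\times\sigma)\ll q^{n/2+\eps}T^{-1/2}$. Since $N=n+1$, we have $T^{1/2}=q^{\delta_n}$, and \eqref{main} follows. \qed

\section{Modifications for Theorem \ref{thm2}}

Fix $\pi_\infty$ and $\sigma_\infty$, and let all constants depend on them. The bound \eqref{edge} and the inequality following it remain valid. The spherical vectors were used in three places.

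\smallskip\noindent\emph{The integral representation.} By Jacquet \cite[Theorem 2.7]{Jac09}, there are finitely many pairs $(W_i,W_i')$ of $\mathrm O(N)$-finite and $\mathrm O(n)$-finite Whittaker functions whose local integrals in \eqref{JPSS} add up to $L(s,\pi_\infty\times\sigma_\infty)$. For each $i$, define $\varphi_\pi$, $\varphi_\sigma$ and $F_g$ with these archimedean components. Let $I_m(s)$ be the sum over $i$ of the resulting integrals. Then Proposition \ref{integral} and \eqref{trunc} hold for this sum, and we estimate each summand of $I_m^\flat$ separately.

\smallskip\noindent\emph{The mass estimates.} Lemma \ref{mass} is now needed for pure tensors whose archimedean component is proportional to one of finitely many fixed vectors. These are the $W_i$, the $W_i'$, and their images under $g\mapsto{}^tg^{-1}$. For each of them the integral in \eqref{stade} converges when $s\geq1$ \cite[\S3]{JS81}, and so is $O(1)$. Changing between two fixed archimedean vectors multiplies the global norm by a fixed constant. The proof of the lemma is otherwise the same.

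\smallskip\noindent\emph{The inequality \eqref{mean}.} By a theorem of Harish-Chandra \cite[Theorem 1]{HC66}, there is a smooth function $f_i$ on $\SL_N(\R)$, supported in $\mathcal U$, with $\pi_\infty(f_i)W_i=W_i$. Thus $F_g=\int f_i(b)F_{gb}\,db$, and \eqref{mean} follows from Cauchy's inequality.

\smallskip
No other step involves the archimedean components. This proves Theorem \ref{thm2}. \qed

\end{document}
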